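# Quadratic descent for Albert algebras and Serre's classification problem in characteristic 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Albert algebras over any field of characteristic 3 are classified by their invariants $f_3,f_5,g_3$. In every characteristic different from 2, we prove that isotopic Albert algebras with the same $f_5$ are isomorphic, and we reduce the classification problem to first Tits constructions. It follows that in characteristic $\ne2$ every group of type $F_4$ is $R$-trivial. We also construct a homogeneous Albert division algebra that is not a first Tits construction, answering a question of Petersson and Thakur.

## 1. Introduction

Serre [Se] asked whether Albert algebras, or equivalently groups of type $F_4$, are classified by their invariants $f_3,f_5,g_3$. This is widely regarded as the principal open problem on Albert algebras [GH, §6]. The following was known.

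* Reduced algebras are classified by $f_3$ and $f_5$ (Springer).
* The invariants classify second Tits constructions arising from a fixed algebra with involution (Parimala, Sridharan and Thakur [PST]).
* Algebras with the same invariants become isomorphic over two extensions of coprime degrees (Rost [Ro]).

A preprint of Chernousov, Lourdeaux and Pianzola [CLP] announces that $g_3$ classifies first Tits constructions. We have not verified that preprint, and nothing below depends on it.

Beyond first Tits constructions the problem was open even within one isotopy class. Petersson and Thakur [PT] study *homogeneous* algebras, those isomorphic to all their isotopes. They leave open whether an Albert algebra is homogeneous when all its isotopes have the same invariants. They also ask whether every homogeneous Albert division algebra is a first Tits construction.

Write $k_q$ for the quadratic closure of a field $k$.

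**Theorem A.** *Let $\operatorname{char}k\neq2$, and let $A,A'$ be Albert $k$-algebras with the same $f_3$ and $f_5$. Each of the following conditions implies $A\cong A'$.*

1. *$A$ and $A'$ are isotopic.*
2. *$A$ and $A'$ become isomorphic over $k_q$.*
3. *$g_3(A)=g_3(A')$, and $g_3$ classifies first Tits constructions over $k$.*

**Theorem B.** *Over any field of characteristic 3, Albert algebras are classified up to isomorphism by $f_3,f_5,g_3$, and up to isotopy by $f_3,g_3$.*

**Theorem C.** *Every group of type $F_4$ over a field of characteristic $\ne2$ is $R$-trivial.*

For division algebras, Theorem C was known for first Tits constructions [ACP2, Th2] and for homogeneous algebras [Th2].

**Theorem D.** *In characteristic $\neq2$, an Albert algebra is homogeneous if and only if all its isotopes have $f_5=0$. Over $\mathbb C(x,y,z)$ there is a homogeneous Albert division algebra that is not a first Tits construction.*

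We do not treat characteristic 2, and outside characteristic 3 we do not prove that $g_3$ classifies first Tits constructions. If the statement announced in [CLP] is granted, Theorem A(3) answers Serre's question in every characteristic $\ne2$.

The proofs use three devices. We deform torsors along rational curves, as Gille and Merkurjev did for norm principles. We detect nine-dimensional subalgebras by the isotropy of a group of type $E_6$. Finally, we separate the 2-primary and 3-primary parts of an Albert algebra using $D_4\times D_4\subset E_8$, the subgroup familiar from the triality construction of the magic square.

## 2. Results that we use

Throughout, $\operatorname{char}k\ne2$ and $k_s$ is a separable closure. Albert algebras over finite fields are split, so we assume $k$ infinite. Rational points are then dense in every connected reductive $k$-group. Cohomology of group schemes is flat cohomology. A *subsystem subgroup* is one generated over $k_s$ by the root groups of a closed root subsystem.

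We write $N,T,\sharp,\times$ for the norm, trace, adjoint and linearized adjoint of an Albert algebra $A$. Its group of norm similarities is $\mathrm{Str}(A)$. For $x=\sum\xi_ie_i+\sum x_i[jl]\in\mathrm{Her}_3(C)$, with $(ijl)$ running over the cyclic permutations of $(123)$,

$$
\begin{aligned}
N(x)&=\xi_1\xi_2\xi_3-\textstyle\sum\xi_i\,n_C(x_i)+t_C(x_1x_2x_3),\\
x^\sharp&=\textstyle\sum(\xi_j\xi_l-n_C(x_i))e_i+\sum(\overline{x_jx_l}-\xi_ix_i)[jl].
\end{aligned}\tag{2.1}
$$

An element $y\neq0$ has *rank one* if $y^\sharp=0$. Over $\bar k$ these elements form one orbit of $\mathrm{Str}(A)$. They satisfy

$$(y\times x)^\sharp=T(y,x^\sharp)y,\qquad U_yx=T(y,x)y,\qquad (U_xy)^\sharp=0.\tag{2.2}$$

The space $y\times A$ has dimension 10, and $z^\sharp=q_y(z)y$ defines a nondegenerate quadratic form $q_y$ on it.

General references for the following facts are [GPR], [KMRT, Ch. IX] and [PT, §§2–3].

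**(F1)** The invariants commute with field extension, and $f_3,g_3$ are isotopy invariants. The class $g_3$ is killed by 3, and it is nonzero exactly for division algebras. All other Albert algebras are reduced and are classified by $f_3,f_5$. The trace form and $f_3$ determine $f_5$.

**(F2)** $A$ is a first Tits construction $J(D,c)$ if and only if $f_3(A)=0$. Such algebras are homogeneous [PR1], and $g_3(J(D,c))=[D]\cup(c)$. The algebra $J(D,c)$ depends only on $c$ modulo $\mathrm{Nrd}(D^\times)$. It is split if $c\in\mathrm{Nrd}(D^\times)$ and is a division algebra otherwise. If $D^+\subset A$, then $A\cong J(D,c')$ for some $c'$. Applying (F1) to $J(D,c'/c)$, we obtain

$$D^+\subset A\ \text{ and }\ g_3(A)=[D]\cup(c)\quad\Longrightarrow\quad A\cong J(D,c).\tag{2.3}$$

**(F3)** Let $L\subset A$ be a separable cubic subfield. If $v$ is invertible and $v,v^\sharp\in L^\perp$, then $L$ and $v$ generate the first Tits construction $J(L,N(v))$. If $L$ is cyclic, then $J(L,b)\cong(L,\sigma,b)^+$.

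**(F4)** A cubic field extension reduces an Albert division algebra if and only if it embeds in some isotope [PR2].

**(F5)** Every cubic subfield of an Albert division algebra $A$ lies in a nine-dimensional subalgebra $H(B,\tau)$. (Adjoin a further element of nonzero trace and use [GPR, Thm. 46.8].) Here $\tau$ is a unitary involution, and the centre $K$ of $B$ may be split. Then $A$ is a second Tits construction

$$J(u,\mu)=J(B,\tau,u,\mu)=H(B,\tau)\oplus B,\qquad N_B(u)=\mu\bar\mu=1 .$$

The algebra $J(u,1)$ is reduced. Over a field splitting $K$, the isomorphism class of $J(u,\mu)$ does not depend on $u$. We have $f_3(J(u,\mu))=f_3(\tau_u)$, where $\tau_u=\mathrm{Int}(u)\circ\tau$, and there is a $u_0$ of norm 1 with $f_3(\tau_{u_0})=0$.

The automorphisms fixing $H(B,\tau)$ pointwise form the group $\mathrm{SU}(B,\tau_u)$, acting on the summand $B$ by right multiplication. Its centre is $\boldsymbol\mu=\{z\in K^\times:z\bar z=z^3=1\}$. The map $(x_0,x)\mapsto(x_0,xz)$, with $z^3=\mu$ and $z\bar z=1$, shows that $J(u,\mu)$ is the twist of $J(u,1)$ by a class $(\mu)\in H^1(k,\boldsymbol\mu)$.

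**(F6)** Let $\iota,\iota'$ be embeddings of a cubic étale algebra $L$ in $A$. There are $\varphi\in\mathrm{Str}(A)(k)$ and $w\in L^\times$ with $\varphi(\iota'(x))=\iota(xw)$ for all $x\in L$ [GP, Thm. B].

**(F7)** $\mathrm{Str}(A)$ is $R$-trivial [ACP1, Th1].

For a closed point $\mathfrak p\in\mathbb P^1_k$, let $O_{\mathfrak p}$ be the completed local ring, $F_{\mathfrak p}$ its fraction field and $k(\mathfrak p)$ its residue field. The next lemma is well known.

**Lemma 2.1.** *Let $G$ be a connected semisimple $k$-group and $\xi$ a $G$-torsor over $k(t)$. Suppose that for each $\mathfrak p$, the torsor $\xi_{F_{\mathfrak p}}$ extends to a torsor $\xi_{\mathfrak p}$ over $O_{\mathfrak p}$. Then the special fibres of $\xi_0$ and $\xi_1$ are isomorphic.*

*Proof.* Spread $\xi$ out over an open set not containing $0$ or $1$. Patch it with the $\xi_{\mathfrak p}$ at the remaining points [Ha, Lemma 4.1.3] to get a torsor over $\mathbb P^1_k$. After twisting $G$, we may assume its fibre at $0$ is trivial. It is then Zariski locally trivial [Gi, Cor. 3.10]. ∎

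**Lemma 2.2.** *For a ternary hermitian form $h$ over $K/k$, the map $H^1(k,\boldsymbol\mu)\to H^1(k,\mathrm{SU}(h))$ is trivial.*

*Proof.* In an orthogonal basis, $\boldsymbol\mu$ lies in the torus $\{\mathrm{diag}(z,z,z^{-2}):z\bar z=1\}$, whose $H^1$ is killed by 2. ∎

## 3. Marked algebras

Fix a cubic étale algebra $L$. A *marked algebra* $\mathcal A=(A,\iota)$ is an Albert algebra with an embedding $\iota:L\to A$. Write $A=\iota(L)\oplus V$ with $V=\iota(L)^\perp$. The *$L$-component* of $\iota(\lambda)+v$ is $\lambda$.

Over $k_s$, every marked algebra is $\mathrm{Her}_3(C)$ with its diagonal idempotents $e_1,e_2,e_3$. There $V=V_1\oplus V_2\oplus V_3$, with $V_i=C[jl]$. By (2.1), the torus $S=R_{L/k}\mathbb G_m$ embeds in $\mathrm{Str}(A)$ through

$$s\cdot e_i=s_js_ls_i^{-1}e_i,\qquad s\cdot v=s_iv\quad(v\in V_i).$$

The group $\mathrm{Aut}(\mathcal A)$ is the derived group of the centralizer of $S$. It is simply connected of type $D_4$. Its centre $Z$ is the kernel of the isogeny $S\to R_{L/k}\mathbb G_m$, $s\mapsto s\cdot1$.

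For $\lambda\in L^\times$, let $\mathcal A^\lambda$ be the isotope $A^{(\lambda)}$ marked by $x\mapsto\iota(x\lambda^{-1})$. It has the same $V$, the same $S$ and the same automorphism group as $\mathcal A$, and $(\mathcal A^\lambda)^{\lambda'}=\mathcal A^{\lambda\lambda'}$. We call the $\mathcal A^\lambda$ *similar* to $\mathcal A$.

An element $s\in S(k_s)$ with $s\cdot1=\lambda^{-1}$ is an isomorphism $\mathcal A\to\mathcal A^\lambda$ over $k_s$. Since $H^1(k,S)=1$, the marked algebras similar to $\mathcal A$ are exactly its twists by $H^1(k,Z)$. Fact (F6) says that two markings of the same algebra are similar.

For an octonion algebra $C$, the group $S_3$ acts on $\mathrm{Her}_3(C)$ through permutation matrices. Twisting by the $S_3$-torsor of $L$ gives a marked reduced algebra $\mathcal H(C)$ with octonion algebra $C$. The matrix with all entries 1 descends to a rank one element $y_C$. Its $L$-component in $\mathcal H(C)^\lambda$ is $\lambda$.

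**Lemma 3.1.** *Suppose $\mathcal R=(R,\iota)$ contains a rank one element $y$ with invertible $L$-component $\lambda$. Then $\mathcal R\cong\mathcal H(C)^\lambda$, where $C$ is the octonion algebra of $R$. In particular, if $L$ is a field, marked reduced algebras with the same $f_3$ are similar.*

*Proof.* Replacing $\mathcal R$ by $\mathcal R^{1/\lambda}$, we may assume $\lambda=1$. Over $k_s$ write $y=1+\sum x_i[jl]$. By (2.1), $n_C(x_i)=1$ and $\overline{x_jx_l}=x_i$. Jacobson's coordinatization theorem lets us choose coordinates with $x_2=x_3=1$, and then $x_1=1$.

Thus $(\mathcal R,y)$ is a twisted form of $(\mathcal H(C),y_C)$. The automorphism group of this pair is $\mathrm{Aut}(C)$. Hence $\mathcal R\cong\mathcal H(C')$ for some $C'$, and comparing $f_3$ gives $C'\cong C$.

For the last assertion, take for $y$ a primitive idempotent. It has trace 1, so its $L$-component is nonzero. ∎

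## 4. Isotopes

In this section $L$ is a field, and $R$ is a reduced Albert algebra containing $L$, with octonion algebra $C$. Let $\mathcal E$ be the variety of embeddings $L\to R$. Over $k_s$ it is the variety of frames of idempotents $(e_1',e_2',e_3')$. It has dimension 24 and is homogeneous under $\mathrm{Aut}(R)$.

A three-dimensional analogue of the next result, due to Kuznetsov and Prokhorov [KP], suggested its statement.

**Proposition 4.1.** *$\mathcal E$ is $k$-rational.*

*Proof.* Let $(e_i)$ be the frame of the given embedding. Let $Q_i\subset\mathbb P(e_i\times R_{k_s})$ be the 8-dimensional quadric $q_{e_i}=0$. The product $Q_1\times Q_2\times Q_3$ descends to $R_{L/k}Q$ for a smooth quadric $Q$ over $L$. By (2.2), the formula $p_i=e_i\times e_i'$ defines a rational $k$-map

$$\Phi:\mathcal E\dashrightarrow R_{L/k}Q,\qquad (e_i')\mapsto([p_i]).$$

Since $\mathcal E(k)$ is dense, $Q$ has an $L$-point, so $R_{L/k}Q$ is rational. Both varieties have dimension 24. It therefore suffices to find a rational left inverse of $\Phi$ over $\bar k$.

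Put $P=p_1\times R_{\bar k}$ and define $\psi:P\to P$ by

$$\psi(x)=p_1\times(p_3\times(p_2\times x)).$$

For $x\in P$, (2.2) gives $q_{p_2}(p_2\times x)=T(p_1,p_2)q_{p_1}(x)$. Repeating this, $\psi$ is a similitude of $q_{p_1}$ with multiplier

$$\kappa=T(p_1,p_2)T(p_2,p_3)T(p_3,p_1).$$

Let $m_{ij}=T(e_i,e_j')$. Linearizing (2.2) gives

$$p_2\times e_1=(e_2\times e_2')\times(e_2\times e_3)=T(p_2,e_3)e_2=m_{12}e_2 .$$

Permuting indices cyclically, and exchanging the two frames, we get

$$\psi(e_1)=\alpha e_1,\quad\psi(e_1')=\alpha'e_1',\qquad\alpha=m_{12}m_{23}m_{31},\quad\alpha'=m_{21}m_{32}m_{13}.$$

When $\alpha\alpha'\neq0$, both $e_1$ and $e_1'$ lie in $P$. They form a hyperbolic pair because $e_1\times e_1'=p_1$. Hence $\alpha\alpha'=\kappa$.

Now $\alpha=T(p_2,e_3)T(p_3,e_1)T(p_1,e_2)$ is a function of the $p_i$. So the space $\ker(\psi-\kappa/\alpha)$ depends only on $([p_i])$, and it contains $e_1'$. If it is a line, we recover $e_1'$ rationally as its element of trace 1. The same applies to $e_2'$ and $e_3'$. By semicontinuity, it remains to find one frame with $\alpha\alpha'\ne0$ for which the kernel is a line.

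Let the $e'_j\in\mathrm{Her}_3(\bar k)$ be the projections onto the columns of a matrix $(o_{ij})\in\mathrm{SO}_3$, so that $m_{ij}=o_{ij}^2$. The product of general rotations in the coordinate planes $12$ and $23$ has $o_{31}$ as its only zero entry. This matrix and its transpose show that $\alpha$, $\alpha'$ and $\alpha-\alpha'$ are nonzero functions on $\mathrm{SO}_3$. Choose a matrix at which none of them vanishes.

For this frame, $\psi$ commutes with $G_2=\mathrm{Aut}(C)$. The $G_2$-module $R_{\bar k}$ is the sum of six trivial modules and three irreducible modules of dimension 7. So the orthogonal complement of $\langle e_1,e_1'\rangle$ in $P$ is the orthogonal sum of irreducible modules of dimensions 1 and 7. On each, $\psi$ is a scalar with square $\kappa\ne\alpha'^2$. Thus $\alpha'$ is a simple eigenvalue. ∎

**Lemma 4.2.** *Let $p\in L^\times$ satisfy $R^{(p)}\cong R$. There is $p(t)\in L(t)^\times$, regular at $0$ and $1$, with $p(0)\in k^\times$, $p(1)\in k^\times p$, and $R_{k(t)}^{(p(t))}\cong R_{k(t)}$.*

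*Proof.* By Lemma 3.1, $R$ with its marking is $\mathcal H(C)^{\lambda_0}$ for some $\lambda_0$. Put $\lambda_1=\lambda_0p$. Both $\mathcal H(C)^{\lambda_0}$ and $\mathcal H(C)^{\lambda_1}$ have underlying algebra isomorphic to $R$. Transporting their markings and $y_C$ gives embeddings $\iota_0,\iota_1\in\mathcal E(k)$ and rank one elements $y_0,y_1\in R$. The $L$-component of $y_m$ with respect to $\iota_m$ is $\lambda_m$.

Move each pair $(\iota_m,y_m)$ by a general element of $\mathrm{Aut}(R)(k)$. By Proposition 4.1, we may then assume that $\iota_0,\iota_1$ lie in an open set isomorphic to an open subset of affine space. Join them by a rational curve $\iota(t)$.

By density, there is a rank one $z\in R$ with $T(y_0,z)T(y_1,z)\neq0$. By (2.2), the element

$$y(t)=U_{(1-t)y_0+ty_1}\,z$$

has rank one, and $y(m)\in k^\times y_m$ for $m=0,1$. Let $\lambda(t)$ be its $L$-component with respect to $\iota(t)$. By Lemma 3.1, $\mathcal H(C)^{\lambda(t)}$ has underlying algebra $R_{k(t)}$. Take $p(t)=\lambda(t)/\lambda_0$. ∎

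**Proof of Theorem A(1).** By (F1) we may assume that $A$ is a division algebra. Write $A'=A^{(p)}$. Replacing $p$ by $U_xp$ does not change the isomorphism class of $A'$, and $x\mapsto U_xp$ is dominant. So we may assume that $L=k[p]$ is a separable cubic field.

Write $A=J(u,\mu)$ with $L\subset H(B,\tau)$, and put $R=J(u,1)$. Both are marked by $L$. Since $L$ splits $B$, (F5) and Lemma 2.2 give:

$(*)$ *$A$ and $R$ are isomorphic as marked algebras over every field $F\supset k$ for which $L\otimes F$ is not a field.*

Take $F=L$, which has odd degree. By Springer's theorem, $R$ has the same $f_3,f_5$ as $A$, and $R^{(p)}$ has the same $f_3,f_5$ as $A^{(p)}$. Hence $R^{(p)}\cong R$.

Choose $p(t)$ as in Lemma 4.2, and consider $A_{k(t)}^{(p(t))}$ over $F_{\mathfrak p}$.

* If $L\otimes F_{\mathfrak p}$ is not a field, this algebra is isomorphic to $R^{(p(t))}\cong R$ by $(*)$. So it extends to $O_{\mathfrak p}$.
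* If $L\otimes F_{\mathfrak p}$ is a field, it is unramified over $F_{\mathfrak p}$. Then $p(t)$ is a scalar times a unit $w$, and the algebra extends as $(A\otimes O_{\mathfrak p})^{(w)}$.

The special fibres at $0$ and $1$ are $A$ and $A^{(p)}$. Lemma 2.1, applied to $\mathrm{Aut}(A)$, shows that they are isomorphic. ∎

## 5. First Tits constructions and $E_6$

Fix a cyclic cubic field extension $L/k$ and $D=(L,\sigma,b)$. By Wedderburn's theorem, every division algebra of degree 3 has this form.

Let $\mathcal A$ be a marked algebra. Write $\sigma$ also for the semilinear map $1\otimes\sigma$ of $A\otimes L$, and number the idempotents so that $\sigma e_i=e_{i+1}$. Put

$$s=(b,1,1)\in S(L),\qquad\theta=s\circ\sigma .$$

Then $\theta^3=b$, so $\theta$ defines a cocycle in the adjoint group $\mathrm{Str}(A)/\mathbb G_m$. The algebra $A$ defines a torsor under the split adjoint group of type $E_6$. Let $\eta(\mathcal A)$ be the twist of that torsor by $\theta$.

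Let $G(\mathcal A)$ be the corresponding simply connected group, of inner type $E_6$. Its Lie algebra consists of the infinitesimal isometries of the norm of $A\otimes L$ that commute with $\theta$.

This construction works over any $k$-algebra $\Lambda$, for Albert algebras marked by $L\otimes\Lambda$, and it commutes with base change. Similar marked algebras give the same torsor. By (F6), over a field it depends only on $A$, so we write $\eta(A)$ and $G(A)$.

**Lemma 5.1.** *Over any extension field of $k$, the group $G(J(D,c))$ contains a split subsystem subgroup $\mathrm{SL}_3$, and $\eta(J(D,c))$ does not depend on $c$.*

*Proof.* Mark $J(D,c)=D^3$ by $L\subset D$. Its norm is

$$N_D(x_0)+cN_D(x_1)+c^2N_D(x_2)-cT_D(x_0x_1x_2).$$

Three commuting subsystem subgroups $G_0,G_1,G_2\cong\mathrm{SL}_1(D)$ act by

$$(x_0,x_1,x_2)\mapsto(g_0x_0g_1^{-1},\,g_1x_1g_2^{-1},\,g_2x_2g_0^{-1}).$$

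An element $r\in S$ acts by $(x_0,x_1,x_2)\mapsto(N_L(r)r^{-1}x_0r^{-1},\,rx_1,\,x_2r)$. So it acts on $G_1$ by conjugation by $r$, and on $G_0$ by conjugation by $r^{-1}$.

The class of $\theta$ in $H^1(S/\mathbb G_m)=\mathrm{Br}(L/k)$ is $\pm[D]$. Twisting therefore turns one of $G_0,G_1$ into the split group $\mathrm{SL}_3$.

Changing $c$ twists the marked algebra by the centre $\mu_3$ of $G_2$. Modulo scalars, the centres of $G_0,G_1,G_2$ coincide. So this twist factors through $H^1(\mathrm{SL}_3)=1$. ∎

**Proposition 5.2.** *If $G(A)$ contains a split subsystem subgroup $\mathrm{SL}_2$, then $A$ contains $D^+$.*

*Proof.* The Lie algebra of $G(A)$ contains a root vector $X$. Over $\bar k$ all root vectors are conjugate. In the model $J(M_3,1)$, one of them is

$$(x_0,x_1,x_2)\mapsto(-x_0n,\,nx_1,\,0),$$

where $n$ is any nilpotent matrix of rank one. This shows that $X(x)^\sharp=0$ for all $x$. Taking $n_{11}\ne0$ shows that the $e_1$-coefficient of $X(e_1)$ does not vanish identically on the orbit of $X$. After conjugating by a general element of $G(A)(k)$, we may assume that this coefficient is nonzero.

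Differentiating $(ge_i)^\sharp=0$ gives $e_i\times X(e_i)=0$. Hence

$$X(e_i)=h_ie_i+w_i+w_i',\qquad w_i\in V_{i+1},\quad w_i'\in V_{i+2}.$$

Regard $w_i,w_i'$ as octonions and use (2.1).

* The equation $X(e_i)^\sharp=0$ gives $n_C(w_i)=0$.
* The $V_1$-component of $X(e_1)\times X(e_2)=0$ gives $\overline{w_1w_2}=h_1w_2'$.
* The $e_1$-coefficient of $X(e_2)\times X(e_3)=0$ gives $n_C(w_2',w_3)=h_2h_3$.

Therefore $t_C(w_3w_1w_2)=h_1h_2h_3$.

Applying $X\theta=\theta X$ to $e_i$ gives

$$h_{i+1}=\sigma h_i,\qquad w_{i+1}=(s_{i+1}/s_i)\,\sigma w_i .$$

It follows that

$$v=w_1/h_1+b\,w_2/h_2+b\,w_3/h_3$$

is fixed by $\sigma$, so $v\in V$. By (2.1), $v^\sharp\in V$ and $N(v)=b^2$. By (F3), $A$ contains $(L,\sigma,b^2)^+\cong(D^{\mathrm{op}})^+=D^+$. ∎

We will use the following remark twice. Over any field $F\supset k$, a first Tits construction that is split by $L\otimes F$ admits a marking by $L\otimes F$. If the algebra is split, use $\mathcal H(C)$ with $C$ split. Otherwise use (F4) and homogeneity.

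**Proposition 5.3.** *First Tits constructions $A,A'$ that become isomorphic over a quadratic extension $K/k$ are isomorphic.*

*Proof.* They have the same $g_3$, so we may assume that $A=J(D,c)$ is a division algebra. Then $L$ splits $A'$, so $A'$ admits a marking. Put $G=G(A')$. By Proposition 5.2 and (2.3), it suffices to find a split subsystem $\mathrm{SL}_2$ in $G$.

The group $G_L$ is split. By Lemma 5.1, $G_K$ contains a split subsystem $\mathrm{SL}_3$. The centralizer of a split maximal torus of this $\mathrm{SL}_3$ is a Levi subgroup, of type $A_2\times A_2$, of a $K$-parabolic subgroup $P$. This type of parabolic is self-opposite. By density of rational points in $R_{K/k}G_K$, we may assume that $P$ is opposite to its Galois conjugate $\bar P$.

Then $M=P\cap\bar P$ is defined over $k$. Let $M'$ be its derived group. The roots orthogonal to those of $M'$ give a $k$-subgroup $H$ of type $A_2$. It commutes with $M'$, and the central torus of $M$ is a maximal torus of $H$. In particular $H_K$ is split.

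Since $G$ is inner, a Galois element that is nontrivial on $K$ acts on the roots by an element of $w_0W_M$, where $w_0$ is the longest Weyl element. Such an element inverts the central torus of $M$ and exchanges the two factors of $M'$. Hence $H=\mathrm{SU}(h)$ for a ternary hermitian form $h$ over $K/k$, and $M'$ is a Weil restriction from $K$.

We show that $h$ is isotropic over $L$. The group $M_{LK}$ is a Levi subgroup of a parabolic subgroup of a split group, so it is split. Thus $M'_L$ has rank 2.

Choose an isotropic ternary hermitian form $h'$ over $LK/L$ with the same discriminant as $h$. Let $\xi\in H^1(L,H)$ be the corresponding class. The twist of $G_L$ by $\xi$ contains $\mathrm{SU}(h')\cdot M'_L$, so it has rank at least 3. An inner group of type $E_6$ has rank 0, 2 or 6 [Ti], so this twist is split. The image of $\xi$ in $H^1(L,G)$ therefore comes from the centre. It is trivial, because the centre lies in a split torus.

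The inclusion $H\subset G$ has Rost multiplier 1, so the Rost invariant of $\xi$ vanishes. This invariant is the Arason invariant of $q_{h'}-q_h$, where $q_h(x)=h(x,x)$ [KMRT, §31]. The form $q_{h'}$ is Witt equivalent to a binary form $q_0$. So $q_h\perp-q_0$ is an 8-dimensional form in $I^3L$ with trivial Arason invariant, and is hyperbolic. Its 6-dimensional subform $q_h$ is then isotropic over $L$.

By Springer's theorem, $h$ is isotropic over $k$. Hence $H$ contains the required $\mathrm{SL}_2$. ∎

**Proposition 5.4.** *Let $D,D'$ be central simple algebras of degree 3, and let $c\ne0$ be a reduced norm of $D\otimes D'^{\mathrm{op}}$. Then $J(D,c)\cong J(D',c)$.*

*Proof.* The two algebras have the same $g_3$. We may assume that $D=(L,\sigma,b)$ is a division algebra, that $D\not\cong D'$, and that $c\neq1$.

Write $c=N_{E/k}(x)$, where $E$ is a maximal subfield of the division algebra Brauer equivalent to $D\otimes D'^{\mathrm{op}}$. Put

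$$c(t)=N_{E(t)/k(t)}(1-t+tx),\qquad A_t=J(D'_{k(t)},c(t)).$$

Since $E\otimes L$ splits $D'$, the element $c(t)$ is a reduced norm of $D'_{L(t)}$. So $L(t)$ splits $A_t$, and $\eta(A_t)$ is defined.

The polynomial $c(t)$ has degree $[E:k]$, which is divisible by 3. Its only zero has residue field $k(x)$ and multiplicity $[E:k(x)]$. If that multiplicity is prime to 3, then $D\cong D'$ over $k(x)$. So each closed point $\mathfrak p$ of $\mathbb P^1$ falls into one of two cases.

*Case 1: the valuation of $c(t)$ at $\mathfrak p$ is divisible by 3.* Dividing $c(t)$ by a cube extends $A_t$ to a first Tits construction over $O_{\mathfrak p}$. Over each factor of $L\otimes O_{\mathfrak p}$ its norm has a primitive zero. So its special fibre is split by $L\otimes k(\mathfrak p)$ and admits a marking.

The characteristic polynomial map is smooth at elements with separable characteristic polynomial. Applying Hensel's lemma to the image of a generator of $L$, we lift the marking to $O_{\mathfrak p}$. Hence $\eta(A_t)$ extends to $O_{\mathfrak p}$.

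*Case 2: $D\cong D'$ over $k(\mathfrak p)$.* Then $D\cong D'$ over $O_{\mathfrak p}$, so $A_t\cong J(D,c(t))$ over $F_{\mathfrak p}$. By Lemma 5.1, $\eta(A_t)=\eta(J(D,1))$ over $F_{\mathfrak p}$, and this torsor extends.

The points $0$ and $1$ are in Case 1, with special fibres the split algebra and $J(D',c)$. Lemma 2.1 gives $\eta(J(D',c))=\eta(J(D,1))$. By Lemma 5.1 and Proposition 5.2, $J(D',c)$ contains $D^+$. Now apply (2.3). ∎

## 6. Reduction to first Tits constructions

Fix a separable cubic field extension $L/k$. Let $\mathcal A_0=\mathcal H(C_0)$ with $C_0$ split, and put $H_0=\mathrm{Aut}(\mathcal A_0)$. Consider

$$H_0\subset F_4\subset E_6\subset M\subset E_8,$$

where the last four groups are split and $M$ is the standard Levi subgroup with derived group $E_6$. Each Albert algebra $A$ defines a class $\varepsilon(A)\in H^1(k,E_8)$.

The map $H^1(k,M)\to H^1(k,E_8)$ is injective, by the rational conjugacy of parabolic subgroups. Both $M$ and $\mathrm{Str}(A_0)$ are central extensions of adjoint $E_6$ by split tori, so their $H^1$ inject into that of adjoint $E_6$. Therefore

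$$\varepsilon(A)=\varepsilon(A')\iff A\text{ and }A'\text{ are isotopic}.\tag{6.1}$$

The roots of $E_8$ orthogonal to those of $H_0$ give a simply connected $k$-subgroup $H_0'$ of type $D_4$, commuting with $H_0$. Over $k_s$, the remaining root spaces form the module

$$(8_1\otimes8_1')\oplus(8_2\otimes8_2')\oplus(8_3\otimes8_3').$$

Hence $H_0$ and $H_0'$ have the same centre $Z$, and both are trialitarian with cubic field $L$. The group $H_0$ contains the split group $\mathrm{Aut}(C_0)$, and $H_0'$ contains the split $\mathrm{SL}_3$ centralizing $E_6$. Both therefore have rank 2 and are quasi-split [Ti].

Choose an isomorphism $H_0\cong H_0'$. It gives a homomorphism $H_0\times H_0\to E_8$. Marked algebras are classified by $H^1(k,H_0)$, so each pair of marked algebras defines a class $\varepsilon(\mathcal A,\mathcal B)\in H^1(k,E_8)$.

Clearly $\varepsilon(\mathcal A,\mathcal A_0)=\varepsilon(A)$. Because the two centres coincide, a twist of the second argument by $H^1(k,Z)$ can be moved to the first. With (6.1) this gives

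$$\varepsilon(\mathcal A^\lambda,\mathcal A_0^{\lambda'})=\varepsilon(A)\qquad(\lambda,\lambda'\in L^\times).\tag{6.2}$$

Let $L\subset H(B,\tau)$, and write $\mathcal J(u,\mu)$ for $J(u,\mu)$ with the resulting marking. The key point is that $\mu$ can also be moved from one argument to the other.

**Lemma 6.1.** *For all $u,u',\mu$ as in (F5) and all $\lambda,\lambda'\in L^\times$,*

$$\varepsilon\big(\mathcal J(u,\mu)^\lambda,\ \mathcal J(u',1)^{\lambda'}\big)=\varepsilon\big(\mathcal J(u,1)^\lambda,\ \mathcal J(u',\mu)^{\lambda'}\big).$$

*Proof.* Let $G$ be the twist of $E_8$ by the pair $(\mathcal J(u,1)^\lambda,\mathcal J(u',1)^{\lambda'})$. It contains commuting subsystem subgroups

$$H_1=\mathrm{SU}(B,\tau_u),\qquad H_2=\mathrm{SU}(B,\tau_{u'}).$$

Let $i_1,i_2:\boldsymbol\mu\to G$ be the inclusions of their centres. By (F5), we must show that $i_1$ and $i_2$ induce the same map on $H^1$.

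Over $k_s$, the roots orthogonal to $H_1H_2$ give two more subgroups $H_3,H_4$ of type $A_2$. Fix a homomorphism $K\to k_s$, and let $U_1,U_2$ be the resulting natural modules of $H_1,H_2$. We can number $H_3,H_4$ and choose their 3-dimensional modules $U_3,U_4$ so that the root spaces outside $H_1H_2H_3H_4$ form the modules

$$U_1\otimes U_2\otimes U_3,\quad U_1\otimes U_2^*\otimes U_4,\quad U_1\otimes U_3^*\otimes U_4^*,\quad U_2\otimes U_3^*\otimes U_4$$

and their duals.

A Galois element either preserves both $U_1$ and $U_2$ or dualizes both. So it preserves the second module up to duality, and $H_4$ is defined over $k$.

For $z^3=1$, the central element $(z,z^{-1},1,z)$ acts trivially on all these modules, so it is trivial in $G$. Thus the centre of $H_4$ is the image of $i_4=i_2i_1^{-1}:\boldsymbol\mu\to G$.

Over $K$, or over $k$ if $K$ is split, the module $U_1\otimes U_2^*\otimes U_4$ is defined and absolutely irreducible. The Tits classes of $U_1$ and $U_2^*$ are $[B]$ and $-[B]$. So the Tits class of $U_4$ is trivial, and $H_4=\mathrm{SU}(h)$ for a ternary hermitian form $h$ over $K/k$.

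Finally, $i_1=i_2i_4^{-1}$ factors through $H_2\times H_4$. By Lemma 2.2, its second component induces the trivial map on $H^1$. ∎

**Proposition 6.2.** *Let $A,A'$ be Albert division algebras with the same $f_3$ and $g_3$. There are first Tits constructions $A_1,A_1'$ over $k$ such that*

* *$A_1\cong A$ and $A_1'\cong A'$ over $k_q$;*
* *if $A_1\cong A_1'$, then $A$ and $A'$ are isotopic.*

*Proof.* Choose a separable cubic subfield $L\subset A$. It kills $g_3$, so by (F4) it embeds in an isotope of $A'$. Over $k_q$ every Albert algebra has $f_3=0$ and is homogeneous. We may therefore replace $A'$ by that isotope.

Write the marked algebra $A$ as $\mathcal J(u,\mu)$. With $u_0$ as in (F5), put

$$\mathcal R=\mathcal J(u,1),\qquad\mathcal A_1=\mathcal J(u_0,\mu).$$

Then $A_1$ is a first Tits construction, isomorphic to $A$ over $k_q$. The algebra $\mathcal J(u_0,1)$ is split, hence similar to $\mathcal A_0$. Lemma 6.1 and (6.2) give

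$$\varepsilon(\mathcal R^\lambda,\mathcal A_1^{\lambda'})=\varepsilon(A)\qquad\text{for all }\lambda,\lambda'\in L^\times.$$

Define $\mathcal R'$ and $\mathcal A_1'$ in the same way from $A'$. By Lemma 3.1, $\mathcal R'$ is similar to $\mathcal R$. If $A_1\cong A_1'$, then $\mathcal A_1'$ is similar to $\mathcal A_1$ by (F6). Hence

$$\varepsilon(A')=\varepsilon(\mathcal R',\mathcal A_1')=\varepsilon(A),$$

and (6.1) applies. ∎

**Proof of Theorem A(2) and A(3).** Restriction to $k_q$ is injective on 3-torsion cohomology. So in both cases $g_3(A)=g_3(A')$, and by (F1) we may assume that both are division algebras. Take $A_1,A_1'$ from Proposition 6.2.

In case (2), they become isomorphic over a finite tower of quadratic extensions, so they are isomorphic by Proposition 5.3. In case (3), they have the same $g_3$, so they are isomorphic by hypothesis. In either case $A$ and $A'$ are isotopic, and part (1) applies. ∎

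## 7. Characteristic 3

Let $\operatorname{char}k=3$. Write $\wp(x)=x^3-x$ and $\operatorname{dlog}x=dx/x$. The 3-torsion of $\mathrm{Br}(k)$ and the group containing $g_3$ are the cokernels, for $n=1$ and $n=2$, of

$$\wp:\Omega^n_k\to\Omega^n_k/d\Omega_k^{n-1},\qquad x\bigwedge\operatorname{dlog}y_i\mapsto\wp(x)\bigwedge\operatorname{dlog}y_i .$$

The cyclic algebra $[a,b)$ has class $a\operatorname{dlog}b$. By [PR3],

$$g_3(J([a,b),c))=a\operatorname{dlog}b\wedge\operatorname{dlog}c .$$

By (F3), $J([a,b),c)$ contains $[a,c)^+=[a,c^{-1})^+$. So (2.3) gives

$$J([a,b),c)\cong J([a,c^{-1}),b).\tag{7.1}$$

Put $W=\wp(k)+ck^3+c^2k^3$. The forms $cx^3\operatorname{dlog}c$ and $c^2x^3\operatorname{dlog}c$ are exact, so $[a,c^{-1})$ depends only on $a$ modulo $W$. By (7.1), **$J([a,b),c)$ depends only on $a$ modulo $W$.**

We use the following result ([Ka]; see [GS, §9.6]).

**Kato's lemma.** *Let $k$ be finitely generated, with 3-basis $b_1,\dots,b_r$. Order the forms $\omega_{ij}=\operatorname{dlog}b_i\wedge\operatorname{dlog}b_j$, $i<j$, lexicographically. Let $\Omega_{<s}$ be the span of those preceding $\omega_s$. If $\wp(x)\omega_s\in\Omega_{<s}+d\Omega^1$, then $x\omega_s\in\Omega_{<s}+\ker\wp$ over some finite extension of degree prime to 3.*

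**Lemma 7.1.** *Suppose $db\wedge dc\ne0$, and put $\alpha=a\operatorname{dlog}b-a'\operatorname{dlog}b'$. Suppose $\operatorname{dlog}c\wedge\alpha$ vanishes in the cokernel of $\wp$. Then, after changing $a$ and $a'$ by elements of $W$, we have $\alpha\in dk+k\operatorname{dlog}c$.*

*Proof.* We may assume $k$ finitely generated. Choose a 3-basis with $b_1=c$ and $b_2=b$. If $c,b,b'$ are 3-independent, take $b_3=b'$ and $I=\{2,3\}$. Otherwise take $I=\{2\}$. In both cases

$$\alpha\equiv\sum_{i\in I}a_i\operatorname{dlog}b_i\pmod{k\operatorname{dlog}c},$$

and we are free to change each $a_i$ by an element of $W$. The $\omega_{1i}$ with $i\in I$ form an initial segment of the lexicographic order.

Write $\operatorname{dlog}c\wedge\alpha\equiv\sum\wp(x_s)\omega_s$ modulo exact forms. If the largest index with $x_s\ne0$ is outside the initial segment, Kato's lemma removes it, changing only earlier coefficients. After finitely many steps, only the initial segment occurs, over an extension of degree prime to 3. That extension is separable, and its trace commutes with $d$ and $\wp$. So such an expression already exists over $k$. Changing the $a_i$ by elements of $\wp(k)$, we may assume that $\operatorname{dlog}c\wedge\alpha$ is exact.

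Now write

$$\sum_{i\in I}a_i\operatorname{dlog}b_i=\sum_m m\,\alpha_m .$$

Here $m$ runs over the monomials in the 3-basis with exponents $0,1,2$, and each $\alpha_m$ is a $k^3$-linear combination of the $\operatorname{dlog}b_i$, $i\in I$. On the component of the de Rham complex indexed by $m$, the differential is multiplication by $\operatorname{dlog}m$. Exactness therefore gives

$$\alpha_1=0,\qquad\operatorname{dlog}m\wedge\operatorname{dlog}c\wedge\alpha_m=0\quad\text{for all }m.$$

If $m\notin\{1,c,c^2\}$, it follows that $\alpha_m\in k^3\operatorname{dlog}m+k^3\operatorname{dlog}c$. Then $m\alpha_m\in dk+k\operatorname{dlog}c$. The terms with $m=c$ or $c^2$ are removed by changing the $a_i$ by elements of $ck^3+c^2k^3$. ∎

**Proof of Theorem B.** Let $A,A'$ have the same invariants. By Theorem A(2) we may assume that $k$ is quadratically closed. By (F1) we may assume that both are division algebras. Both are then first Tits constructions. Write $A=J([a,b),c)$. Since $g_3(A)\neq0$, we have $db\wedge dc\neq0$.

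The field $k(c^{1/3})$ splits $A$, and hence $A'$. By (F4) and homogeneity it embeds in $A'$. By (F5) it lies in a nine-dimensional subalgebra. As $k$ has no quadratic extensions, that subalgebra is $D_1^+$ for an algebra $D_1$ of degree 3.

Since $D_1$ contains $c^{1/3}$, Albert's theorem on $p$-algebras gives $D_1=[a',c)$ for some $a'$ [GS, §9.1]. By (F2) and (7.1),

$$A'\cong J([a',b'),c)\qquad\text{for some }b'\in k^\times.$$

The equality $g_3(A)=g_3(A')$ is the hypothesis of Lemma 7.1. Changing $a,a'$ by elements of $W$ does not change $A,A'$. So we may assume that $[a,b)\otimes[a',b')^{\mathrm{op}}$ is Brauer equivalent to $[w,c)$ for some $w$. The element $c$ is a reduced norm of $[w,c)$, so Proposition 5.4 gives $A\cong A'$.

This proves the classification up to isomorphism over every field of characteristic 3. The classification up to isotopy follows from it and Proposition 6.2 for division algebras. For reduced algebras it is classical. ∎

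## 8. $R$-triviality and homogeneity

**Proof of Theorem C.** Let $G=\mathrm{Aut}(A)$. Embed it diagonally in

$$\Gamma=\mathrm{Str}(A)\times\mathrm{SO}(A,T).$$

The group $\Gamma$ is $R$-trivial by (F7) and the rationality of special orthogonal groups.

Over any field $F\supset k$, a class in the kernel of $H^1(F,G)\to H^1(F,\Gamma)$ is an isotope of $A_F$ with the same trace form. By (F1) and Theorem A(1), it is trivial. Applying this to the generic fibre of $\Gamma\to\Gamma/G$, we see that this map has a rational section. So there are a dense open $U\subset\Gamma$, stable under right translation by $G$, and a morphism $r:U\to G$ with $r(xg)=r(x)g$.

Let $g\in G(F)$ and choose $x\in U(F)$. There is $\gamma(t)\in\Gamma(F(t))$, regular at $0$ and $1$, with $\gamma(0)=x$ and $\gamma(1)=xg$. Then $r(x)^{-1}r(\gamma(t))$ is a rational curve joining $1$ to $g$. ∎

**Proof of Theorem D.** Every Albert algebra has an isotope with $f_5=0$ [PT, §5]. The first assertion therefore follows from Theorem A(1).

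The field $k=\mathbb C(x,y,z)$ is $C_3$, so all its 5-fold Pfister forms are hyperbolic. Hence every Albert $k$-algebra is homogeneous. It remains to construct one with $g_3\ne0$ and $f_3\neq0$.

Let $K=k(\delta)$ with $\delta^2=1-x$, and put

$$\beta=\frac{y+\delta}{y-\delta},\qquad\mu=\frac{z+\delta}{z-\delta}.$$

Let $\zeta$ be a primitive cube root of unity. Let $B$ be the $K$-algebra generated by $i,j$ with $i^3=x$, $j^3=\beta$ and $ji=\zeta ij$. It has a unitary involution $\tau$ with $\tau(i)=i$ and $\tau(j)=j^{-1}$. Put

$$w=y+zi+i^2,\qquad u=w^3/N_B(w),\qquad A=J(B,\tau,u,\mu).$$

Over $K=\mathbb C(\delta,\beta,\mu)$, the class $g_3(A)$ is, up to sign, the symbol $(1-\delta^2,\beta,\mu)$. Successive residues show that it is nonzero. So $A$ is a division algebra.

Over $\mathbb C(y,z)((1-x))$, the algebra $k(i)$ splits. Its three idempotents are $\tau$-symmetric and are permuted by the unitary element $j$. So $\tau$ is adjoint to $\langle1,1,1\rangle$, and $\tau_u$ is adjoint to $\langle w_0,w_1,w_2\rangle$, where $w_m$ is a unit with residue $y+z\zeta^m+\zeta^{2m}$. Therefore $f_3(A)$ becomes

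$$\langle\!\langle1-x,\ w_0/w_2,\ w_1/w_2\rangle\!\rangle .$$

The residues of $w_0/w_2$ and $w_1/w_2$ are independent generators of $\mathbb C(y,z)$, so this form is anisotropic. Thus $f_3(A)\neq0$, and $A$ is not a first Tits construction. ∎
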